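\documentclass[12pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\UpperPerron}{\overline{H}}
\newcommand{\LowerPerron}{\underline{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Removable sets and uniqueness]{Removable sets and uniqueness for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The removable compact sets for bounded solutions of the porous medium equation are exactly the polar sets of the heat equation when $1<m<3$, but not when $m\geq3$. As a consequence, for $m\geq 3$ the problem with zero lateral boundary values has two continuous solutions of finite energy in a suitable noncylindrical open set, and resolutivity fails. For $1<m<2$, uniqueness and resolutivity hold for this problem in every bounded open set.
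\end{abstract}

\maketitle

\section{Introduction}

The porous medium equation
\[
\frac{\partial u}{\partial t}-\Delta u^m=0,\qquad m>1,
\]
is uniformly parabolic as long as a bounded solution stays away from zero. Its general theory can be found in \cite{DK} and \cite{V}. One might therefore expect bounded solutions to have the same exceptional sets, and the same uniqueness properties, as solutions of the heat equation \cite{Watson}. We show that once the value zero is allowed, this depends on the exponent $m$.

We consider the problem
\begin{equation}\label{eq:problem}
\begin{cases}
\dfrac{\partial u}{\partial t}-\Delta u^m=0&\text{in }\Upsilon,\\
u=0&\text{on }\partial\Upsilon\cap\{0<t<T\},\\
u=u_0&\text{on }\partial\Upsilon\cap\{t=0\},
\end{cases}
\end{equation}
for nonnegative functions in a bounded open set $\Upsilon\subset\R^N\times(0,T)$. For cylinders with an arbitrary base, Kinnunen, Lindqvist and Lukkari \cite{KLL} proved the comparison principle and the resolutivity of continuous boundary functions. They left both questions open for general sets. Abdulla \cite{Abdulla} had obtained uniqueness under geometric conditions on the boundary. In arbitrary open sets, Avelin and Lukkari \cite{AL} gave a comparison principle for functions of finite energy when the supersolution is positive on the boundary, and Bj\"orn, Bj\"orn, Gianazza and Siljander \cite{BBGS} gave one with a strict inequality on the boundary. Neither of these two principles covers \eqref{eq:problem}. For the $p$-parabolic equation, Avelin and Parviainen \cite{AP} have recently proved resolutivity in all bounded open sets.

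A related question is which compact sets are \emph{removable} for bounded solutions. For the heat equation these are the polar sets, that is, the sets of zero thermal capacity. Quasilinear equations are treated in \cite{GZ}, and the $p$-parabolic equation in \cite{AS} and \cite{MS}. Our first main result is that the classical characterization holds for the porous medium equation if and only if $m<3$ (Theorems~\ref{thm:removable} and~\ref{thm:nonremovable}). The critical exponent is the same in every dimension $N\geq1$.

Our second main result is that \eqref{eq:problem} is ill posed when $m\geq3$ and $N\geq 2$. For every nontrivial continuous $u_0$ with compact support there is an open set in which \eqref{eq:problem} has two solutions. Both have finite energy and are continuous up to the boundary (Theorem~\ref{thm:nonunique}). Thus comparison and resolutivity fail even for smooth boundary values, and the positivity assumption in \cite{AL} and the strict inequality in \cite{BBGS} cannot be dropped. In contrast, for $1<m<2$ the boundary values in \eqref{eq:problem} are resolutive and determine the solution in every bounded open set (Theorem~\ref{thm:resolutive}). We do not settle uniqueness in the range $2\leq m<3$.

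The exponent three has a simple explanation. At the level $u$, the diffusion length is about $u^{(m-1)/2}$ times that of the heat equation. We construct a sink whose parts act on each other only through layers of this width. While its heat potential $\sigma$ grows, the solution decreases at the rate $\mathrm du/\mathrm d\sigma\approx-u^{(m-1)/2}$, so that $\sigma$ can become infinite exactly when $m\geq3$. To prove that no sink does better, we establish a Fourier estimate for bounded functions whose equation has a finite measure on the right-hand side. The second solution of \eqref{eq:problem} is obtained by screening a nonremovable polar set with a tree of thin tubes. The uniqueness proof uses a logarithmic entropy for pairs of solutions. It is related to the contractions that Chmaycem, Jazar and Monneau \cite{CJM} found for $\abs{m-1}<1$.

\section{Weak solutions and weak subsolutions}

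In this section we fix the terminology and list the known results that will be used. All solutions, subsolutions and supersolutions are \emph{nonnegative and bounded}, and $m>1$. The operators $\nabla$, $\Div$ and $\Delta$ act in the space variables, and $\chi_E$ is the characteristic function of $E$.

\begin{definition}
A function $u$ is a \emph{subsolution} in an open set $\Upsilon\subset\R^{N+1}$ if $\nabla u^m\in L^2_{loc}(\Upsilon)$ and the distribution $\Delta u^m-\partial_tu$ is a nonnegative measure, called the \emph{Riesz measure} of $u$. It is a \emph{solution} if this measure vanishes. A compact set $K$ is \emph{removable} if, for every open $\Upsilon\supset K$, every solution in $\Upsilon\setminus K$ extends to a solution in $\Upsilon$.
\end{definition}

Uniformly bounded solutions are locally equicontinuous, see \cite{DF,V}. The Caccioppoli estimate bounds $\nabla u^m$ in $L^2_{loc}$ in terms of $\sup u$ for every subsolution $u$. Hence solutions and subsolutions are preserved under bounded almost everywhere convergence. Let $\beta$ be smooth and convex with $\beta=0$ near zero, and let $B(z)=\int_0^zmk^{m-1}\beta'(k)\dif k$. Testing with $\beta'(u)\varphi$ gives
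\begin{equation}\label{eq:chain}
\Delta B(u)-\partial_t\beta(u)\geq m\beta''(u)u^{m-1}\abs{\nabla u}^2
\end{equation}
for every subsolution. Similarly, if $k>0$, then $w=(u-k)_+$ satisfies the uniformly parabolic inequality
\begin{equation}\label{eq:linear}
\partial_tw\leq\Div(a\nabla w),\qquad a=m\max\{u,k\}^{m-1}.
\end{equation}
For solutions we also have $\partial_t(k-u)_+\leq\Delta(k^m-u^m)_+$.

As in \cite{KLL}, a \emph{viscosity subsolution} is an upper semicontinuous function that obeys the comparison principle with continuous solutions in compactly contained cylinders, and similarly for supersolutions. Viscosity subsolutions are subsolutions. Conversely, the essential upper limit of a subsolution agrees with it almost everywhere and is a viscosity subsolution, see \cite[Sections 3 and 4]{BBGS}. We use this representative unless another one is specified. The comparison principle of \cite{KLL} states that a viscosity subsolution $u$ and a viscosity supersolution $v$ in a bounded open cylinder satisfy $u\leq v$ if $\limsup u\leq\liminf v$ at every point of the parabolic boundary.

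Our constructions take place in $\Pi=\T\times(0,\infty)$, where $\T$ is a flat torus so large that the bounded sets under consideration lie inside one period. For $f\in L^\infty(\T)$, $f\geq0$, let $S_tf$ be the unique bounded solution with initial values $f$, see \cite{V}. The semigroup $S_t$ preserves order and mass, is a contraction in $L^1$, and has finite speed of propagation. The solution is continuous up to $t=0$ if $f$ is continuous, and it is smooth for $t>0$ if $\inf f>0$. We record three consequences.

\begin{enumerate}
\item[(S1)] Every subsolution $w$ in $\Pi$ satisfies $w(\cdot,t)\leq S_{t-s}w(\cdot,s)$ for $0<s<t$.
\item[(S2)] If $f_j\to f$ weakly-$*$ in $L^\infty$, then $S_tf_j\to S_tf$ locally uniformly in $\Pi$.
\item[(S3)] For $c\geq0$ and $r,\eps>0$ there is $\tau>0$ such that $S_tf(x)\leq c+\eps$ for $0<t\leq\tau$, whenever $0\leq f\leq1$ and $f\leq c$ in $B(x,r)$.
\end{enumerate}
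Here (S1) is the comparison principle, (S2) follows from equicontinuity and uniqueness, and (S3) follows by comparison with a solution having continuous initial values.

Let $\Gamma$ be the heat kernel. A compact set $K$ is \emph{polar} if $\Gamma*\lambda=\infty$ on $K$ for some finite measure $\lambda$. A compact set that is not polar carries a nonzero measure $\lambda$ with $\Gamma*\lambda\leq1$, see \cite{Watson}. The following lemma and its proof go back to Pierre \cite{Pierre}.

\begin{lemma}\label{lem:cutoff}
Let $K$ be a compact polar subset of an open set $V$. There are smooth functions $\zeta_j\geq0$, supported in a fixed compact subset of $V$, such that $\zeta_j\geq1$ near $K$ and $\partial_t\zeta_j=\Div X_j+f_j$. Here $X_j$ and $f_j$ are supported in the same compact set, and
\[
\norm{\zeta_j}_2+\norm{\nabla\zeta_j}_2+\norm{X_j}_2+\norm{f_j}_2\to0.
\]
\end{lemma}

\begin{proof}
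Let $\eps>0$, and fix $\eta\in C_0^\infty(V)$ with $\eta\geq0$ and $\eta=1$ near $K$. We may assume that $\lambda$ has compact support. Mollifying a small multiple of it, we find a nonnegative $\phi\in C_0^\infty$ with $\norm\phi_1\leq\eps$ and $\Gamma*\phi>1$ on $K$. Put $h=\beta(\Gamma*\phi)$, where $\beta\leq2$ is smooth, concave and nondecreasing, and $\beta(z)=z$ for $z\leq1$. Fix a time $T$ later than the support of $\eta$. Then $h_t-\Delta h\geq0$, and its integral over $\{t<T\}$ equals $\int h(x,T)\dif x\leq\eps$. Multiplying by $h$, we obtain
\[
\norm{h(\cdot,T)}_2^2+2\norm{\nabla h}_{L^2(t<T)}^2\leq4\eps .
\]
Solve $-z_t-\Delta z=-2\Delta h$ for $t<T$, with $z(\cdot,T)=h(\cdot,T)$. Since
\[
-(z-h)_t-\Delta(z-h)=h_t-\Delta h\geq0,
\]
we have $z\geq h$. The energy estimate gives $\sup_t\norm{z(\cdot,t)}_2^2+\norm{\nabla z}_2^2\leq C\eps$, and $z_t=\Div(2\nabla h-\nabla z)$. We take $\zeta=\eta z$ and let $\eps\to0$.
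\end{proof}

\section{Cuts}

We impose boundary values by resetting a solution at finitely many instants. A \emph{cut} is a set $F=\bigcup_sF_s\times\{s\}\subset\Pi$, where $s$ runs through finitely many times and the $F_s$ are Borel sets.

Fix $u_0\in C(\T)$ with $0\leq u_0\leq1$, and let $0\leq\sigma<1$. The function $u_F^\sigma$ starts from $\max\{u_0,\sigma\}$, evolves by $S_t$ between the times of $F$, and is reset to $\sigma$ on $F_s$ immediately after each time $s$. Thus $u_F^\sigma(\cdot,s)$ denotes the values before the reset. It is a subsolution with values in $[\sigma,1]$, increasing in $u_0$ and $\sigma$ and decreasing in $F$. We omit $\sigma$ when it is zero, and we write $v_F^\sigma$ when $u_0\equiv1$. By (S1), every subsolution $w$ in $\Pi$ has the following property:
\begin{equation}\label{eq:maximal}
\text{if $w\leq S_tu_0$ in $\Pi$ and $w\leq\sigma$ on $F$, then $w\leq u_F^\sigma$ in $\Pi$.}
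\end{equation}

For an open set $U\subset\Pi$, let $F_n$ consist of the slices of $U$ at the times $k2^{-n}$, $1\leq k\leq4^n$. The functions $u_{F_n}^\sigma$ decrease almost everywhere to a subsolution $u_U^\sigma$. It is a solution outside $\overline U$, and $u_U^\sigma=\sigma$ in $U$ by (S3).

\begin{definition}
The \emph{loss} caused by a cut $F$, and by an open set $U$, is
\[
\Lambda(F)=\sum_s\int_{F_s}u_F(x,s)\dif x,\qquad \Lambda(U)=\sup_{F\subset U}\Lambda(F).
\]
We write $\Lambda_1$ when $u_0\equiv1$.
\end{definition}

The monotonicity of $u_F$ shows that $\Lambda\leq\Lambda_1$, and that the loss is subadditive on cuts and countably subadditive on open sets. By conservation of mass, $\Lambda(F)=\int(u_0-u_F(\cdot,t))\dif x$ for $t$ later than $F$, so the loss increases with $F$. In view of \eqref{eq:maximal}, we also have
\begin{equation}\label{eq:loss}
\Lambda(U)=\int_\T\big(u_0(x)-u_U(x,t)\big)\dif x\quad\text{for $t$ later than $\overline U$.}
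\end{equation}

Let $\sigma>0$, and let $\nu$ be the Riesz measure of $v=v_F^\sigma$. Then $\nu(\Pi)$ is the mass removed by the resets. At each reset, $\frac12\int(1-v)^2\dif x$ increases by at most the removed mass. Since $v\geq v_F$, this gives
\begin{equation}\label{eq:energy}
\max\Big\{m\sigma^{m-1}\norm{\nabla v}_2^2,\ \sup_t\int_\T(1-v)\dif x\Big\}\leq\nu(\Pi)\leq\Lambda_1(F).
\end{equation}

\begin{lemma}\label{lem:criterion}
Let $K\subset\Pi$ be compact. If $\Lambda_1(U)\geq c_0>0$ for all open $U\supset K$, then $K$ is not removable.
\end{lemma}

\begin{proof}
Let $K_n$ be the $1/n$-neighbourhood of $K$. The functions $v_{K_n}$ increase to a solution in $\Pi\setminus K$. It equals one for small times, and by \eqref{eq:loss} its mass is at most $\abs\T-c_0$ for large times. An extension across $K$ would conserve mass.
\end{proof}

\section{Removable sets}

The positive half of our first main result reads as follows.

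\begin{theorem}[Removability]\label{thm:removable}
Every removable compact set is polar. If $1<m<3$, then every compact polar set is removable.
\end{theorem}

A solution outside a polar set extends as a subsolution, and the task is to show that its Riesz measure vanishes. We decompose the function into dyadic layers and use the following estimate in the intrinsic time scale of each layer. The Fourier transform is unitary, with $(\xi,\omega)$ dual to $(x,t)$.

\begin{proposition}\label{prop:tail}
Let $w$ and $W$ be bounded functions with compact support in $\R^{N+1}$ such that $\nabla w,\nabla W\in L^2$ and $\mu=\partial_tw-\Delta W$ is a finite signed measure. Put
\[
M=\norm{\nabla w}_2^2+\norm{\nabla W}_2^2+(\norm w_\infty+\norm W_\infty)\norm\mu .
\]
Then, for $R=2^n$, $n=1,2,\dots$,
\[
\iint_{\abs\omega\geq R^2\abs\xi^2}\abs\xi^2\abs{\hat w}^2\dif\xi\dif\omega\leq C(N)\frac{n^2}{R}M .
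\]
\end{proposition}

\begin{proof}
By mollification we may assume that $w$ and $W$ are smooth. For a time interval $I$, put
\[
f_I=e^{\abs I\Delta}\int_I\mu(\cdot,t)\dif t .
\]
The equation gives $\abs{f_I}\leq M_0$, where $M_0=C(\norm w_\infty+\norm W_\infty)$. With $\tau$ running through the integer powers of two, define
\[
\kappa_\tau=\abs\xi^2e^{-2\tau\abs\xi^2}\frac{\abs{e^{i\tau\omega}-1}^2}{\omega^2}\abs{\hat\mu}^2,\quad
Z=\sum_\tau\iint\kappa_\tau,\quad
Z_R=\sum_\tau\iint_{R^2\tau\abs\xi^2\leq1}\kappa_\tau .
\]
Since
\[
\kappa_\tau\leq Ce^{-2\tau\abs\xi^2}\abs\xi^2\big(\min\{1,\tau^2\omega^2\}\abs{\hat w}^2+\tau^2\abs\xi^4\abs{\hat W}^2\big),
\]
the sum $Z$ is finite, and
\begin{equation}\label{eq:Z}
Z\leq Z_R+CnM .
\end{equation}
Our aim is the estimate
\begin{equation}\label{eq:ZR}
Z_R\leq Cn^2R^{-1}(Z+M).
\end{equation}

Let $\mathcal D$ be the family of dyadic intervals with lengths between $2^{-L}$ and $2^L$, all translated by the same $\theta\in[0,2^L)$, and put
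\[
Y=\sum_{I\in\mathcal D}\abs I\norm{\nabla f_I}_2^2 .
\]
By Plancherel's theorem, the average of $Y$ over $\theta$ is at most $Z$.

We first show that, at a typical point $x$, one half of $I$ carries almost all of $f_I(x)$. If $I\in\mathcal D$ has the halves $I',I''\in\mathcal D$, put
\[
g_I=f_{I'}+f_{I''},\qquad d_I=(f_I-g_I)^2+\abs{f_{I'}f_{I''}} .
\]
Since $f_I=e^{\abs I\Delta/2}g_I$, we have $\norm{f_I}_1\leq\norm{g_I}_1$ and
\[
\norm{f_I-g_I}_2^2\leq\norm{g_I}_2^2-\norm{f_I}_2^2\leq\abs I\norm{\nabla g_I}_2^2 .
\]
The sum of the right-hand sides is at most $4Y$. For $\abs a,\abs b\leq M_0$,
\[
\abs{ab}\leq\tfrac12\big((a+b)^2-a^2-b^2\big)+M_0\big(\abs a+\abs b-\abs{a+b}\big).
\]
We apply this to $f_{I'}$ and $f_{I''}$, integrate, and sum over $I$. After $g_I$ has been replaced by $f_I$, both sums telescope. In each generation, $\sum\norm{f_I}_1\leq\norm\mu$ and $\sum\norm{f_I}_2^2\leq M_0\norm\mu$. Therefore
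\begin{equation}\label{eq:d}
\sum_I\norm{d_I}_1\leq C(Y+M).
\end{equation}

Next, fix $J\in\mathcal D$ with $\tau=R^{-2}\abs J\geq2^{-L}$, and consider the Euclidean vector
\[
\mathbf f(x)=(f_I(x))_{I\subset J,\,\abs I=\tau}.
\]
To each $I\subset J$ with $\abs I\geq\tau$ we attach a coordinate vector $\mathbf e_I(x)$. If $\abs I=\tau$, it is the one indexed by $I$. Otherwise we label the halves so that $\abs{f_{I'}(x)}\geq\abs{f_{I''}(x)}$ and put $\mathbf e_I(x)=\mathbf e_{I'}(x)$. The vector
\[
f_I\mathbf e_I-f_{I'}\mathbf e_{I'}-f_{I''}\mathbf e_{I''}=(f_I-g_I)\mathbf e_{I'}+f_{I''}(\mathbf e_{I'}-\mathbf e_{I''})
\]
has squared length at most $4d_I$. These vectors are orthogonal within each of the $2n$ generations. Hence $\mathbf v=f_J\mathbf e_J$ satisfies
\begin{equation}\label{eq:sparse}
\abs{\mathbf f-\mathbf v}^2\leq8n\sum_{I\subset J,\,\abs I>\tau}d_I .
\end{equation}

Let $h\in\R^N$ with $\abs h^2=\tau$, and put $x_i=x+ih$. We claim that
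\[
\abs{\mathbf v(x_R)-\mathbf v(x_0)}^2\leq C\sum_{i=1}^R\big(\abs{\mathbf v(x_i)-\mathbf v(x_{i-1})}^2+\abs{f_J(x_i)-f_J(x_0)}^2\big).
\]
This is clear if all the vectors $\mathbf e_J(x_i)$ coincide. Otherwise $\mathbf e_J(x_i)\neq\mathbf e_J(x_{i-1})$ for some $i$, and then $\abs{f_J(x_i)}\leq\abs{\mathbf v(x_i)-\mathbf v(x_{i-1})}$. In this case the right-hand side controls both $f_J(x_0)^2$ and $f_J(x_R)^2$, which proves the claim. We integrate in $x$ and obtain
\[
\norm{\mathbf f(\cdot+Rh)-\mathbf f}_2^2\leq CR\big(\tau\norm{\nabla\mathbf f}_2^2+\abs J\norm{\nabla f_J}_2^2+\norm{\mathbf f-\mathbf v}_2^2\big).
\]
The point is that the factor is $R$ instead of $R^2$.

Now we sum over $J$. Each $d_I$ occurs in \eqref{eq:sparse} for at most $2n$ intervals $J$. Thus \eqref{eq:d} gives
\[
\sum_{I\in\mathcal D,\,R^2\abs I\leq2^L}\norm{f_I(\cdot+R\abs I^{1/2}e)-f_I}_2^2\leq CRn^2(Y+M)
\]
for every unit vector $e\in\R^N$. We sum over the coordinate directions, average over $\theta$, and let $L\to\infty$. The left-hand side becomes
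\[
\sum_\tau\iint\sum_{k=1}^N\frac{\abs{e^{iR\sqrt\tau\xi_k}-1}^2}{\tau\abs\xi^2}\,\kappa_\tau\geq cR^2Z_R ,
\]
and \eqref{eq:ZR} follows.

Using \eqref{eq:Z} and \eqref{eq:ZR} with one large value of $R$, we get $Z\leq CM$. Hence $Z_R\leq Cn^2R^{-1}M$ for all $R$. If $\abs\omega\geq R^2\abs\xi^2$, choose $\tau$ with $1/2<\tau\abs\omega\leq1$. Then $R^2\tau\abs\xi^2\leq1$ and
\[
\abs\xi^2\abs{\hat w}^2\leq\frac{2\abs\xi^2}{\omega^2}\big(\abs{\hat\mu}^2+\abs\xi^4\abs{\hat W}^2\big)\leq C\kappa_\tau+2R^{-4}\abs\xi^2\abs{\hat W}^2 .
\]
An integration finishes the proof.
\end{proof}

The range of $s$ in the next lemma is nonempty exactly when $m<3$.

\begin{lemma}\label{lem:regularity}
Let $u$ be a subsolution in $\Upsilon$ and let $\eta\in C_0^\infty(\Upsilon)$. If
\[
\max\Big\{0,\frac{m-2}{m-1}\Big\}<s<\frac12,
\]
then
\[
[\eta u]_s^2:=\iint\abs\xi^{2-2s}\abs\omega^s\abs{\widehat{\eta u}}^2\dif\xi\dif\omega<\infty .
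\]
\end{lemma}

\begin{proof}
Let $\beta$ be smooth and convex, with $\beta=0$ on $[0,1]$ and $\beta'=1$ on $[2,\infty)$. Put $\beta_\delta(z)=\delta\beta(z/\delta)$, and let $B_\delta$ be the corresponding function in \eqref{eq:chain}. Here $\delta\leq\sup u$ is a power of two, and the constants below do not depend on it. We write $a=\delta^{m-1}$.

The functions $\beta_\delta(u)$ and $B_\delta(u)$ are uniformly bounded. Hence the nonnegative measures $\Delta B_\delta(u)-\partial_t\beta_\delta(u)$ have uniformly bounded mass on the support of $\eta$. The same argument applies to a convex Lipschitz function that vanishes near zero and whose second derivative is at least one on $[1,4]$. Then \eqref{eq:chain} gives
\[
a\iint_{\{\delta<u<4\delta\}\cap\operatorname{supp}\eta}\abs{\nabla u}^2\dif x\dif t\leq C\delta .
\]
Put $w_\delta=\eta(\beta_\delta-\beta_{2\delta})(u)$ and $W_\delta=\eta(B_\delta-B_{2\delta})(u)$. Since $\beta_\delta'-\beta_{2\delta}'$ is bounded by one and supported in $[\delta,4\delta]$, we have
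\[
\abs{w_\delta}+a^{-1}\abs{W_\delta}\leq C\delta,\qquad
a\norm{\nabla w_\delta}_2^2+a^{-1}\norm{\nabla W_\delta}_2^2\leq C\delta,
\]
and $\norm{\partial_tw_\delta-\Delta W_\delta}\leq C$. Thus Proposition~\ref{prop:tail} applies to $w_\delta(x,t/a)$ and $a^{-1}W_\delta(x,t/a)$ with $M\leq C\delta$. As $\sum_nn^22^{(2s-1)n}<\infty$, it yields
\[
\iint\Big(\frac{\abs\omega}{a\abs\xi^2}\Big)^sa\abs\xi^2\abs{\hat w_\delta}^2\dif\xi\dif\omega\leq C\delta .
\]
In other words, $[w_\delta]_s^2\leq C\delta^{1-(1-s)(m-1)}$. The exponent is positive and $\eta u=\sum_\delta w_\delta$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removable}]
Let $K$ be polar, let $u$ be a solution in $\Upsilon\setminus K$, and take $\zeta_j$ from Lemma~\ref{lem:cutoff}. In particular, $K$ has measure zero. Put $\psi_j=\Theta(\zeta_j)$, where $\Theta$ is smooth, $0\leq\Theta\leq1$, $\Theta(0)=1$ and $\Theta=0$ on $[1,\infty)$. Then $\psi_j$ vanishes near $K$, and $\partial_t\psi_j=\Div G_j+g_j$ with
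\[
G_j=\Theta'(\zeta_j)X_j,\qquad g_j=\Theta'(\zeta_j)f_j-\Theta''(\zeta_j)X_j\cdot\nabla\zeta_j .
\]
Thus $1-\psi_j$, $\nabla\psi_j$ and $G_j$ tend to zero in $L^2$, and $g_j\to0$ in $L^1$.

Let $w=(u-k)_+$ with $k>0$, and let $\eta\in C_0^\infty(\Upsilon)$. We test \eqref{eq:linear} with $w\eta^2\psi_j^2$ and integrate the term containing $\Div G_j$ by parts. This gives
\[
\norm{\eta\psi_j\nabla w}_2^2\leq C+C\norm{G_j}_2\norm{\eta\psi_j\nabla w}_2 ,
\]
with $C$ independent of $j$. Hence $\nabla w\in L^2_{loc}(\Upsilon)$. It follows that $\iint w\varphi\,\partial_t\psi_j\to0$ for all $\varphi\in C_0^\infty(\Upsilon)$. Testing with $\varphi\psi_j$, we see that \eqref{eq:linear} holds in all of $\Upsilon$, that is, $\max\{u,k\}$ is a subsolution there. Letting $k\to0$, we conclude that $u$ is a subsolution in $\Upsilon$.

Its Riesz measure $\nu$ is supported in $K$. Choose $\eta=1$ on the supports of all $\zeta_j$. Then
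\[
\nu(K)\leq\iint\big(\eta u\,\partial_t\zeta_j-\nabla u^m\cdot\nabla\zeta_j\big)\dif x\dif t .
\]
The second term tends to zero. Let $m<3$ and let $s$ be as in Lemma~\ref{lem:regularity}. Treating $\abs\omega\leq\abs\xi^2$ and $\abs\omega>\abs\xi^2$ separately, we find that
\[
\abs{\omega\hat\zeta_j}\leq\abs\xi^{1-s}\abs\omega^{s/2}\big(\abs{\xi\hat\zeta_j}+\abs{\hat X_j}\big)+\abs{\hat f_j}.
\]
So the first term is at most $[\eta u]_s(\norm{\nabla\zeta_j}_2+\norm{X_j}_2)+\norm{\eta u}_2\norm{f_j}_2$, which tends to zero as well. Thus $\nu=0$, and $K$ is removable.

Finally, let $m>1$ be arbitrary and suppose that $K\subset\Pi$ is not polar. Let $\lambda\neq0$ be a measure on $K$ with $\Gamma*\lambda\leq1$, and fix a cutoff function $\eta\geq0$ equal to one near $K$. Given an open $U\supset K$, let $h$ be the heat potential of a mollification of $\lambda$ supported in $U\cap\{\eta=1\}$. Then $0\leq h\leq1$ and $\norm{\nabla h}_2^2\leq\lambda(K)$. The subsolution $v=v_U^{\sigma}$ with $\sigma=1/2$ satisfies
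\begin{align*}
\tfrac12\lambda(K)&=\iint(1-v)\eta(h_t-\Delta h)\dif x\dif t\\
&\leq\iint\big(\nabla((1-v)\eta)\cdot\nabla h-\nabla v^m\cdot\nabla(\eta h)-(1-v)h\eta_t\big)\dif x\dif t .
\end{align*}
By \eqref{eq:energy}, this is at most $C\Lambda_1(U)^{1/2}$, with $C$ independent of $U$. Lemma~\ref{lem:criterion} shows that $K$ is not removable.
\end{proof}

\section{A nonremovable polar set}

The restriction on $m$ in Theorem~\ref{thm:removable} is sharp. We prove this in a form suited to Section~\ref{sec:nonunique}.

\begin{theorem}\label{thm:nonremovable}
Let $m\geq3$, and let $V\subset\Pi$ be an open set in which $S_tu_0$ does not vanish identically. There are a compact polar set $K\subset V$ and a constant $c_0>0$ such that $\Lambda(U)\geq c_0$ for every open $U\supset K$. In particular, $K$ is not removable.
\end{theorem}

A \emph{plate} is a set $Q\times\{s\}$, where $Q$ is a cube. A \emph{sink} consists of a weight $\eta>0$ and finitely many disjoint plates, whose cubes are half-open and congruent. Its measure $\nu$ is $\eta$ times the $N$-dimensional Lebesgue measure on the plates. Let $E_s$ be the union of the cubes at the time $s$. The function $w$ of the sink starts from $u_0$, evolves by $S_t$ between the times of the plates, and satisfies
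\[
w(\cdot,s+)=\big(w(\cdot,s)-\eta\chi_{E_s}\big)_+ .
\]
We measure the part of the sink on which $w$ is small by
\[
\mathcal F(r)=\int\min\{1,r/w\}\dif\nu .
\]

We use two operations. Both depend on a small delay $\tau$ and preserve the total mass of $\nu$.
\begin{enumerate}
\item \emph{Halving.} Replace each plate $Q\times\{s\}$ by $Q\times\{s\}$ and $Q\times\{s+\tau\}$, and replace $\eta$ by $\eta/2$.
\item \emph{Staggering.} Divide each cube into cubes of side $\ell$, an even number along each edge, and colour them like a chessboard. Delay the black ones by $\tau=\ell^2/m$, and keep the weight.
\end{enumerate}
Primes refer to the new sink.

\begin{lemma}\label{lem:step}
Let $m\geq3$ and $r\geq2\eta$. Put $r'=r-\eta$ for a halving and $r'=r/(1+C_1\eta)$ for a staggering, where $C_1=2(3e)^N$. Then
\[
\limsup_{\tau\to0}\mathcal F'(r')\leq\mathcal F(r).
\]
\end{lemma}

\begin{proof}
At every time $s$ of the old sink we have
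\begin{equation}\label{eq:lower}
w'(\cdot,s)\geq w(\cdot,s)-o(1)\quad\text{uniformly as }\tau\to0 .
\end{equation}
This is clear at the first time. Suppose that it holds at $s$. For smooth $\varphi\geq0$ the equation gives
\[
\int\varphi\,w'(\cdot,(s+\tau)+)\dif x\geq\int\varphi\,\big(w'(\cdot,s)-\eta\chi_{E_s}\big)\dif x-\tau\norm{\Delta\varphi}_1 .
\]
Thus every weak-$*$ limit of $w'(\cdot,(s+\tau)+)$ is at least $w(\cdot,s+)$, and (S2) gives \eqref{eq:lower} at the next time.

In a halving, \eqref{eq:lower} shows that $w'(\cdot,s+)$ lies above the continuous function $(w(\cdot,s)-\eta)_+$ for small $\tau$. Hence $w'\geq(w(\cdot,s)-\eta)_+-o(1)$ on both new plates. The claim follows, since $(r-\eta)/(y-\eta)\leq r/y$ for $y\geq r$.

In a staggering, the white cubes are handled by \eqref{eq:lower} and $r'\leq r$. Let $B$ be a black cube delayed from the time $s$, and let $y\leq1$ be the value of $w(\cdot,s)$ at its centre. It suffices to prove that
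\begin{equation}\label{eq:black}
\frac1{\abs B}\int_B\min\Big\{1,\frac{r'}{w'(x,s+\tau)}\Big\}\dif x\leq\min\Big\{1,\frac ry\Big\}+o(1)
\end{equation}
uniformly in $B$. We may assume that $y>r$.

Regard $w'$ as a periodic function on $\R^N$, and put
\[
\zeta(x)=\exp\big(-\dist_1(x,B)/(y\ell)\big),
\]
where $\dist_1$ is the distance in the norm $\sum\abs{x_i}$. Then $\Delta\zeta\leq N(y\ell)^{-2}\zeta$ in the sense of distributions, and
\[
\int_{\R^N\setminus B}\zeta\dif x=\big((1+2y)^N-1\big)\abs B\leq3^Ny\abs B .
\]
For $0<k\leq y$ we have $(k^m-(w')^m)_+\leq my^{m-1}(k-w')_+$. Moreover,
\[
N(y\ell)^{-2}\,my^{m-1}\tau=Ny^{m-3}\leq N .
\]
This is the only place where $m\geq3$ is used. Gronwall's inequality now gives
\[
\int_B(k-w'(\cdot,s+\tau))_+\dif x\leq e^N\int_{\R^N}\zeta\,(k-w'(\cdot,s+))_+\dif x .
\]
Here $w'(\cdot,s+)\geq w'(\cdot,s)-\eta\chi_{\R^N\setminus B}$. By \eqref{eq:lower} and the uniform continuity of $w(\cdot,s)$, we also have $\int\zeta(y-w'(\cdot,s))_+\dif x=o(\abs B)$. Taking $k=y$ and $k=y-\eta$, and writing $z=w'(\cdot,s+\tau)$, we arrive at
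\[
\frac1{\abs B}\int_B(y-z)_+\dif x\leq(3e)^N\eta y+o(1),\qquad
\frac1{\abs B}\int_B(y-\eta-z)_+\dif x=o(1).
\]
Since $y\geq2\eta$, the pointwise inequality
\[
\min\Big\{1,\frac{r'}z\Big\}\leq\frac{r'}y+\frac{2r'}{y^2}(y-z)_++\frac1{r'}(y-\eta-z)_+
\]
holds. Its average over $B$ gives \eqref{eq:black}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonremovable}]
Choose a plate $Q_0\times\{t_0\}$, with closure in $V$, on which $S_tu_0\geq y_0>0$. Give it a weight $\eps$ such that $\eps<y_0/16$ and $e^{-C_1\eps}\geq3/4$. The total mass is $M=\eps\abs{Q_0}$, and $\mathcal F(r)<M/4$ for $r=4\eps$.

In round $i=0,1,2,\dots$ we perform $2^i$ staggerings and then one halving, updating $r$ as in Lemma~\ref{lem:step}. The weight during round $i$ is $\eta=2^{-i}\eps$. If $r\geq4\eta$ at the start of the round, then $r\geq3\eta$ after each staggering and $r\geq4(\eta/2)$ after the halving. Hence the lemma applies at every step. We number the operations by $j=1,2,\dots$ and denote the resulting measures, weights and functions by $\nu_j$, $\eta_j$ and $w_j$. The delays are chosen so small that $\overline{Q_0}\times[t_0,t_0+2\tau_1]\subset V$, that $\tau_{j+1}\leq\tau_j/4$, and that $\mathcal F(r)<M/4$ at all stages. In particular,
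\begin{equation}\label{eq:good}
\nu_j(\{w_j<\eta_j\})<M/4 .
\end{equation}

We describe the limit by a random point. Choose $x$ uniformly in $Q_0$. If the $j$th operation is a staggering, let $b_j$ be $1$ or $0$ according as $x$ lies in a black or a white cube. If it is a halving, let $b_j\in\{0,1\}$ be an independent fair coin. The $b_j$ are independent and fair, and $\nu_j/M$ is the law of $(x,t_0+\sum_{i\leq j}b_i\tau_i)$. Therefore $\nu_j$ converges weakly to $\nu$, where $\nu/M$ is the law of
\[
(x,t)=\Big(x,\ t_0+\sum_jb_j\tau_j\Big).
\]

Suppose that the $j$th operation is a staggering with side $\ell_j$, and that $b_j=1$. The black cube containing $x$ has a white neighbour from the same plate. All later delays add up to at most $\tau_j/3$. Thus the descendants of this neighbour carry $\nu$-mass $\eta_j\ell_j^N$ at points $(x',t')$ with
\[
\abs{x-x'}\leq2\sqrt N\ell_j,\qquad\tfrac23\tau_j\leq t-t'\leq\tfrac43\tau_j .
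\]
There $\Gamma(x-x',t-t')\geq c\ell_j^{-N}$, and these time intervals are disjoint for different $j$. Summing over the staggerings, we get
\[
\Gamma*\nu(x,t)\geq c\sum\eta_jb_j .
\]
Each round contributes $\eps$ to $\sum\eta_j$, so the random series diverges almost surely. Hence $\Gamma*\nu=\infty$ almost everywhere with respect to $\nu$, and there is a compact polar set $K\subset V$ with $\nu(K)>3M/4$.

Let $U\supset K$ be open, and fix $j$ with $\nu_j(U)>3M/4$. Let $F$ be the part of the plates of the $j$th sink that lies in $U$. Define $\widetilde w$ like $w_j$, but subtract $\eta_j$ only on $F$. Then $\widetilde w\geq w_j$ and $\widetilde w\geq u_F$. The second inequality shows that $u_F$ loses at least as much mass as $\widetilde w$. By \eqref{eq:good},
\[
\Lambda(U)\geq\sum_s\int_{F_s}\min\{\widetilde w,\eta_j\}\dif x\geq\nu_j(U\cap\{w_j\geq\eta_j\})\geq M/2 .
\]
The last assertion follows from $\Lambda\leq\Lambda_1$ and Lemma~\ref{lem:criterion}.
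\end{proof}

\section{Perron solutions}

From now on $N\geq2$. Let $\Upsilon\subset\R^N\times(0,T)$ be bounded and open, and let $g\in C(\partial\Upsilon)$ be nonnegative.

\begin{definition}
The \emph{upper class} consists of the viscosity supersolutions $v$ in $\Upsilon$ with $\liminf v\geq g$ at every point of $\partial\Upsilon$. The \emph{lower class} consists of the viscosity subsolutions $u$ with $\limsup u\leq g$ at every point of $\partial\Upsilon$. The infimum of the former is $\UpperPerron_g$ and the supremum of the latter is $\LowerPerron_g$. The function $g$ is \emph{resolutive} if $\UpperPerron_g=\LowerPerron_g$.
\end{definition}

Problem \eqref{eq:problem} corresponds to the case $g=0$ for $t>0$. If a solution $u$ attains these values at all boundary points with $t<T$, then $u$ belongs to the upper class, and $u\chi_{\{t\leq T'\}}$ belongs to the lower class for every $T'<T$. Hence
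\begin{equation}\label{eq:between}
\UpperPerron_g\leq u\leq\LowerPerron_g .
\end{equation}

\begin{theorem}[Resolutivity]\label{thm:resolutive}
Let $1<m<2$. If $g=0$ for $t>0$, then $g$ is resolutive. In particular, \eqref{eq:problem} has at most one solution attaining its boundary values continuously.
\end{theorem}

The proof rests on a stability estimate that does not depend on the cut.

\begin{lemma}\label{lem:entropy}
Let $1<m<2$ and $0<\eps<1$. For every cut $F$ and every $t>0$,
\[
\int_\T(u_F^\eps-u_F)(x,t)\dif x\leq\frac{8\abs\T}{(2-m)\log(1/\eps)} .
\]
\end{lemma}

\begin{proof}
Let $0<\sigma<\eps$, and write $p=u_F^\eps$, $q=u_F^\sigma$, $y=p-q$ and $d=\eps-\sigma$. Put $\Phi(z)=\int_0^z\log_+(k/\eps)\dif k$, and define $\Psi$ by
\[
\Psi(\sigma)=\Psi'(\sigma)=0,\qquad\Psi''(z)=\tfrac32\eps^{m-2}z^{1-m}\chi_{(\sigma,\eps)}(z).
\]
Then $0\leq\Psi'\leq3/(4-2m)$. We use the entropy
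\[
\mathcal E=y\log\frac yd-y+d-\frac{\Phi(p)-\Phi(q)}2+\frac{p-\eps}2+\Psi(q).
\]
Note that $\Phi(p)-\Phi(q)\leq y\log(p/\eps)$. Minimizing over $y$, we obtain
\[
\mathcal E\geq d\big(1-\sqrt{p/\eps}\big)+\frac{p-\eps}2\geq0 .
\]
Since $\mathcal E=0$ for $(p,q)=(\eps,\sigma)$, the resets do not increase $\int\mathcal E\dif x$.

Between the resets $p$ and $q$ are smooth, and $\int\mathcal E\dif x$ is continuous up to the endpoints. By the strong maximum principle, either $y\equiv0$ or $y>0$. In the first case $\int\mathcal E\dif x$ clearly does not increase. In the second case, put $s=q/p$ and $\theta=m-1\in(0,1)$. The equation gives
\[
-\frac1m\frac{\mathrm d}{\mathrm dt}\int\mathcal E\dif x
=\int\Big(D+\big(\tfrac12q^{m-2}\chi_{\{q>\eps\}}+\tfrac32\eps^{m-2}\chi_{\{q\leq\eps\}}\big)\abs{\nabla q}^2\Big)\dif x,
\]
where
\[
D=\frac{p^{m-2}}{1-s}\Big(\frac{1+s}2\abs{\nabla p}^2-(1+s^\theta)\nabla p\cdot\nabla q+s^\theta\abs{\nabla q}^2\Big).
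\]
Minimizing over $\nabla p$, we find that $D\geq-\kappa p^{m-2}\abs{\nabla q}^2$, with
\[
\kappa=\frac1{1-s}\Big(\frac{(1+s^\theta)^2}{2(1+s)}-s^\theta\Big)=\frac{(1-s^\theta)^2+2s^\theta(1-s)}{2(1-s^2)} .
\]
Since $s^{\theta/2}+s^{-\theta/2}\leq s^{1/2}+s^{-1/2}$, the first expression gives $\kappa\leq s^{\theta-1}/2$. Since $1-s^\theta\leq1-s$, the second gives $\kappa\leq3/2$. As $p\geq\eps$, it follows that
\[
\kappa p^{m-2}\leq\min\big\{\tfrac12q^{m-2},\tfrac32\eps^{m-2}\big\}.
\]
Hence $\int\mathcal E\dif x$ is nonincreasing.

Initially $0\leq y\leq d$, so that $\mathcal E\leq3/2+3/(4-2m)$. At all times $\mathcal E\geq\frac12y\log(1/\eps)-1$. This gives the stated bound for $\int y\dif x$. Finally, we let $\sigma\to0$ and use the $L^1$ contraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolutive}]
By scaling we may assume that $g\leq1$. Put $\Sigma=\Pi\setminus\Upsilon$, and let $u_0$ be $g(\cdot,0)$ extended by zero. If $u_0(x)>0$, then a small upper half-ball at $(x,0)$ meets $\Upsilon$ but not $\partial\Upsilon$, and so it lies in $\Upsilon$. Thus $(x,0)\notin\overline\Sigma$, and $u_0$ is continuous. Let
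\[
U_n=\{z\in\Pi:\dist(z,\Sigma)<1/n\}.
\]
The functions $u_{U_n}$ belong to the lower class and increase to a solution $h$ in $\Upsilon$.

If $u_0(x)>0$, take a continuous $f$ with small support such that $0\leq f\leq u_0$ and $f(x)=u_0(x)$. For large $n$, the support of $S_tf$ avoids $U_n$ for a short time, and during this time $u_{U_n}\geq S_tf$. Hence $h$ belongs to the upper class, and $\UpperPerron_g\leq h\leq\LowerPerron_g$.

Next we show that $h\leq v$ for every $v$ in the upper class. Let $w$ be constructed like $u_{U_n}$, but from the initial values $(u_0-2\eps)_+$. By continuity and finite speed of propagation, there is $s>0$ such that
\[
w\leq(u_0-\eps)_+\leq v\quad\text{in }\Upsilon\cap\{t\leq s\}.
\]
For $t\geq s$, the function $w$ vanishes outside a compact subset of $\Upsilon$. In each sufficiently short time interval, this subset lies in a cylinder compactly contained in $\Upsilon$ and avoids its lateral boundary. The comparison principle in cylinders, applied successively in overlapping time intervals, gives $w\leq v$ in $\Upsilon$. As $\eps\to0$, we have $w\to u_{U_n}$ in $L^1_{loc}$, and hence locally uniformly outside $\overline U_n$. Letting $n\to\infty$, we get $h\leq v$.

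Finally, let $u$ belong to the lower class, and extend it by zero to $\Pi$. For $0<\eps<1$, the boundary condition and compactness show that $u\leq\eps$ in $U_n$ for large $n$. In particular, $\max\{u,\eps\}$ is a subsolution in $\Pi$ for every $\eps$, and then so is $u$. Moreover, $u\leq S_tu_0$ almost everywhere by (S1). By \eqref{eq:maximal}, $u\leq u_F^\eps$ almost everywhere for all cuts $F\subset U_n$. We apply Lemma~\ref{lem:entropy} to the cuts that define $u_{U_n}$ and obtain
\[
\iint_\Upsilon(u-h)_+\dif x\dif t\leq\iint_\Upsilon(u-u_{U_n})_+\dif x\dif t\leq\frac C{\log(1/\eps)} .
\]
Thus $u\leq h$ almost everywhere. Given a point of $\Upsilon$, we may first replace $u$ by its Poisson modification in a small cylinder around the point, see \cite{KLL}. This is a larger member of the lower class, and it is continuous near the point. Hence $u\leq h$ everywhere, and $\UpperPerron_g=h=\LowerPerron_g$. Uniqueness follows from \eqref{eq:between}.
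\end{proof}

\section{Nonuniqueness}\label{sec:nonunique}

We come to the second main result.

\begin{theorem}[Nonuniqueness]\label{thm:nonunique}
Let $m\geq3$, $N\geq2$ and $T>0$. Let $u_0\not\equiv0$ be nonnegative and continuous with compact support, and let $\Omega$ be a sufficiently large ball. There is a compact set $A\subset\R^N\times(0,T)$ such that problem \eqref{eq:problem} in
\[
\Upsilon=(\Omega\times(0,T))\setminus A
\]
has two distinct solutions $u_1\geq u_2$ with $u_i\in C(\overline\Upsilon)$ and $\nabla u_i^m\in L^2(\Upsilon)$. For the corresponding boundary function, $\LowerPerron_g>\UpperPerron_g$ at some point.
\end{theorem}

The set $A$ will contain the polar set $K$ of Theorem~\ref{thm:nonremovable}. The rest of $A$ causes little loss but forces every subsolution that vanishes on it to vanish on $K$. The two solutions will differ in the amount of mass that disappears at $K$. The first lemma provides the screens. Its sieves are an elementary relative of the perforations in \cite{CM}.

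\begin{lemma}\label{lem:screen}
Let $K$ be a compact polar subset of an open set $V\subset\Pi$, and let $0<\delta<1$. There is a finite union $F\subset V$ of closed plates such that $\Lambda_1(F)<\delta$ and $v_F\leq\delta$ on $K$.
\end{lemma}

\begin{proof}
Put $\sigma=\delta/4$. Take $\zeta=\zeta_j$ from Lemma~\ref{lem:cutoff} and an open set $G$ with $K\subset G\Subset V$ on which $\zeta\geq1$. Let $E$ consist of the slices $G_{k\tau}$ of $G$ at the times $k\tau$, $k=1,2,\dots$. The Riesz measure $\nu$ of $v=v_E^\sigma$ satisfies
\[
\nu(\Pi)\leq\int\zeta\dif\nu\leq\norm{f_j}_1+\big(\norm{X_j}_2+m\norm{\nabla\zeta_j}_2\big)\norm{\nabla v}_2 .
\]
By \eqref{eq:energy} we can fix $j$ so that $\nu(\Pi)<\delta$ for every $\tau$. Choose $r>0$ with $B(x,2r)\times[t-r,t]\subset G$ for all $(x,t)\in K$. Then fix $\tau<r/2$ so small that (S3) holds with $\eps=\sigma$, both for $c=\sigma$ and for $c=3\sigma$.

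The function $(1-\sigma/v(\cdot,k\tau))\chi_{G_{k\tau}}$ has values in $[0,1]$. It is therefore a weak-$*$ limit of characteristic functions of finite unions of closed cubes in $G_{k\tau}$. Let $F_n$ be the corresponding unions of plates. By (S2) and induction, $v_{F_n}(\cdot,k\tau)\to v(\cdot,k\tau)$ uniformly for every $k$. In particular, $\Lambda_1(F_n)\to\nu(\Pi)<\delta$.

Let $(x,t)\in K$ and $k\tau<t\leq(k+1)\tau$. Since $v$ is reset to $\sigma$ in $B(x,2r)$ at the time $(k-1)\tau$, we have $v(\cdot,k\tau)\leq2\sigma$ in $B(x,r)$. Hence $v_{F_n}(\cdot,k\tau)\leq3\sigma$ there, for large $n$ independent of $(x,t)$. Another application of (S3) gives $v_{F_n}(x,t)\leq4\sigma$.
\end{proof}

The second lemma allows us to thicken the plates and to connect them.

\begin{lemma}\label{lem:thicken}
Let $F$ be a finite union of closed plates with $\Lambda_1(F)<\delta$. Let $L\subset\Pi$ be a finite union of closed line segments, none of which lies in a time slice. If $N\geq2$, then $F\cup L$ has an open neighbourhood $O$ with $\Lambda_1(O)<\delta$.
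\end{lemma}

\begin{proof}
By subadditivity, we may treat $F$ and each segment separately. Let $F'\supset F$ be a cut in the $\rho$-neighbourhood of $F$. For a time $s$ of $F$, take a smooth $\varphi$ with $0\leq\varphi\leq1$ and $\varphi=1$ near $F_s$. For small $\rho$, testing with $\varphi$ shows that the mass lost by $v_{F'}$ during $(s-\rho,s+\rho)$ is at most
\[
\int\varphi\,v_F(\cdot,s-\rho)\dif x+2\rho\norm{\Delta\varphi}_1 .
\]
Letting $\rho\to0$ and then $\varphi\to\chi_{F_s}$, we see that the loss caused by the neighbourhood tends to $\Lambda_1(F)$.

For a segment $\{(\gamma(t),t)\}$ we test with $\varphi(x-\gamma(t))$, where $\varphi\geq0$ and $\varphi=1$ near the origin. The loss caused by a small neighbourhood is then at most $C(\norm\varphi_1+\norm{\nabla\varphi}_1+\norm{\Delta\varphi}_1)$. Take $\varphi(x)=\Theta(\log\abs x/\log\eps)$, where $\Theta\geq0$ is smooth, $\Theta=0$ on $(-\infty,1]$ and $\Theta=1$ on $[2,\infty)$. Since $N\geq2$, all three norms tend to zero with $\eps$.
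\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
By scaling we may assume that $u_0\leq1$. Let $\Omega$ contain the support of $S_tu_0$ for $0\leq t\leq T$. Choose an open $V_1\Subset\Omega\times(0,T)$ in which $S_tu_0$ does not vanish identically, and take $K\subset V_1$ and $c_0\leq1$ from Theorem~\ref{thm:nonremovable}. Put $\delta_j=2^{-j-1}c_0$. Let $A_0$ be a closed ball in $(\R^N\setminus\overline\Omega)\times(0,T)$ that is earlier than $V_1$.

By a \emph{tube} we mean a set
\[
\{(x,t):s'\leq t\leq s,\ \abs{x-\gamma(t)}_\infty\leq\rho(t)\},
\]
where $s'<s$, $\gamma$ is affine and $\rho$ is positive and Lipschitz. Its \emph{bottom} is the part where $t=s'$. We construct finite unions of tubes $A_j$ by induction.

Suppose that $V_j\supset K$ is an open subset of $V_1$, and that each of its points is strictly later than some interior point of $A_{j-1}$. For $j\geq2$ we also suppose that this interior point can be chosen within distance $1/j$, and that $V_j$ lies within distance $1/j$ of $K$. Lemma~\ref{lem:screen} gives a finite union of closed plates $F_j\subset V_j$ with
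\begin{equation}\label{eq:screens}
\Lambda_1(F_j)<\delta_j,\qquad v_{F_j}\leq\delta_j\quad\text{on }K .
\end{equation}
The loss caused by a plate is at most its measure. By adding finitely many tiny plates, we may therefore arrange that every point of $K$ is strictly later than some point of $F_j$ at distance less than $1/(j+1)$.

Join the centre of each plate of $F_j$ by a segment to an earlier interior point of $A_{j-1}$, chosen as above. By Lemma~\ref{lem:thicken}, the plates and segments have a neighbourhood $O_j$ with $\Lambda_1(O_j)<\delta_j$. For $j\geq2$ we take it within distance $3/j$ of $K$. Around each segment we place a tube in $O_j$ whose bottom lies in the interior of $A_{j-1}$ and whose top is the plate. For this it is enough to keep $\rho$ very small until just before the top. Let $A_j$ be the union of these tubes. As $F_j$ lies in the closure of the interior of $A_j$, a suitable $V_{j+1}$ exists.

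The sets $A_j$ accumulate only at $K$. Thus
\[
A=K\cup\bigcup_{j\geq1}A_j
\]
is a compact subset of $\R^N\times(0,T)$. Let $U$ be the union of the interiors of the $A_j$, $j\geq1$, and let $K_n$ be the $1/n$-neighbourhood of $K$. Define the subsolutions
\[
u_1=u_U,\qquad u_2=\lim_{n\to\infty}u_{U\cup K_n},
\]
taking their upper semicontinuous representatives. They satisfy $u_2\leq u_1\leq S_tu_0$, vanish in $U$, and are solutions in $\Pi\setminus A$. They agree with $S_tu_0$ for small times and vanish on $\partial\Omega\times[0,T]$. The Caccioppoli estimate on the torus gives $\nabla u_i^m\in L^2(\T\times(0,T))$. For $t$ later than $A$, \eqref{eq:loss} gives
\[
\int(u_0-u_1(\cdot,t))\dif x\leq\sum_{j\geq1}\Lambda_1(O_j)\leq\frac{c_0}2,\qquad
\int(u_0-u_2(\cdot,t))\dif x\geq c_0 .
\]
Hence $u_1\neq u_2$ in $\Upsilon$.

It remains to show that $w=u_i$ vanishes at every point of $A$. Being nonnegative and upper semicontinuous, it is then continuous there. The bottoms of the tubes lie in $U\cup A_0$, where $w=0$. Let $(x_0,t_0)$ be any other point of a tube. Since $\gamma$ and $\rho$ are Lipschitz, $U$ contains a fixed fraction of $B(x_0,r)\times(t_0-2r^2,t_0-r^2)$ for all small $r$. Fix $k>0$, and let $M(r)$ be the essential supremum of $(w-k)_+$ over $B(x_0,2r)\times(t_0-4r^2,t_0+4r^2)$. By \eqref{eq:linear}, $M(r)-(w-k)_+$ is a nonnegative supersolution of a uniformly parabolic equation there, and it equals $M(r)$ in $U$. The weak Harnack inequality \cite{Trudinger} bounds its mean over the earlier cylinder by a constant times its infimum near $(x_0,t_0)$. This gives
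\[
M(r/4)\leq(1-c)M(r),
\]
with $c>0$ independent of $r$. Thus $w(x_0,t_0)\leq k$ for every $k>0$, and $w=0$ on each $A_j$.

In particular, $w=0$ on $F_j$. By \eqref{eq:maximal} and \eqref{eq:screens},
\[
w\leq u_{F_j}\leq v_{F_j}\leq\delta_j\quad\text{on }K
\]
for every $j$. Hence $w=0$ on $K$ as well, and both $u_1$ and $u_2$ solve \eqref{eq:problem}. By \eqref{eq:between}, $\UpperPerron_g\leq u_2\leq u_1\leq\LowerPerron_g$, which proves the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abdulla}
U.~G. Abdulla.
\newblock Well-posedness of the {D}irichlet problem for the non-linear diffusion equation in non-smooth domains.
\newblock {\em Trans. Amer. Math. Soc.}, 357:247--265, 2005.

\bibitem{AL}
B.~Avelin and T.~Lukkari.
\newblock A comparison principle for the porous medium equation and its consequences.
\newblock {\em Rev. Mat. Iberoam.}, 33:573--594, 2017.

\bibitem{AP}
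B.~Avelin and M.~Parviainen.
\newblock Wiener's criterion and resolutivity for the $p$-parabolic equation.
\newblock Preprint, arXiv:2610.26466.

\bibitem{AS}
B.~Avelin and O.~Saari.
\newblock Characterizations of interior polar sets for the degenerate $p$-parabolic equation.
\newblock {\em J. Evol. Equ.}, 17:827--848, 2017.

\bibitem{BBGS}
A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza, and J.~Siljander.
\newblock Boundary regularity for the porous medium equation.
\newblock {\em Arch. Ration. Mech. Anal.}, 230:493--538, 2018.

\bibitem{CJM}
G.~Chmaycem, M.~Jazar, and R.~Monneau.
\newblock A new contraction family for porous medium and fast diffusion equations.
\newblock {\em Arch. Ration. Mech. Anal.}, 221:805--815, 2016.

\bibitem{CM}
D.~Cioranescu and F.~Murat.
\newblock A strange term coming from nowhere.
\newblock In {\em Topics in the mathematical modelling of composite materials}, pages 45--93. Birkh\"auser, Boston, 1997.

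\bibitem{DK}
P.~Daskalopoulos and C.~E. Kenig.
\newblock {\em Degenerate diffusions}.
\newblock European Mathematical Society, Z\"urich, 2007.

\bibitem{DF}
E.~DiBenedetto and A.~Friedman.
\newblock H\"older estimates for nonlinear degenerate parabolic systems.
\newblock {\em J. Reine Angew. Math.}, 357:1--22, 1985.

\bibitem{GZ}
R.~Gariepy and W.~P. Ziemer.
\newblock Removable sets for quasilinear parabolic equations.
\newblock {\em J. London Math. Soc. (2)}, 21:311--318, 1980.

\bibitem{KLL}
J.~Kinnunen, P.~Lindqvist, and T.~Lukkari.
\newblock Perron's method for the porous medium equation.
\newblock {\em J. Eur. Math. Soc.}, 18:2953--2969, 2016.

\bibitem{MS}
K.~Moring and C.~Scheven.
\newblock On notions of $p$-parabolic capacity and applications.
\newblock arXiv:2409.16066.

\bibitem{Pierre}
M.~Pierre.
\newblock Parabolic capacity and {S}obolev spaces.
\newblock {\em SIAM J. Math. Anal.}, 14:522--533, 1983.

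\bibitem{Trudinger}
N.~S. Trudinger.
\newblock Pointwise estimates and quasilinear parabolic equations.
\newblock {\em Comm. Pure Appl. Math.}, 21:205--226, 1968.

\bibitem{V}
J.~L. V\'azquez.
\newblock {\em The porous medium equation. Mathematical theory}.
\newblock Oxford University Press, Oxford, 2007.

\bibitem{Watson}
N.~A. Watson.
\newblock {\em Introduction to heat potential theory}.
\newblock American Mathematical Society, Providence, RI, 2012.

\end{thebibliography}
\end{document}
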